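\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\f}{\varphi}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ein}{Ein}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\id}{id}

\numberwithin{equation}{section}
\newtheorem*{ta}{Theorem A}
\newtheorem*{cb}{Corollary B}
\newtheorem*{tc}{Theorem C}
\newtheorem{pr}{Proposition}[section]
\newtheorem{lm}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{de}{Definition}[section]
\newtheorem{re}{Remark}[section]

\begin{document}

\title[Lorentzian conformal vector fields]
{Normal forms of smooth Lorentzian conformal vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a conformal vector field on a smooth Lorentzian manifold of
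dimension at least three is smoothly conjugate, near each of its zeros, to a
conformal vector field of Minkowski space. This answers the normal form question
of Frances and Melnick in Lorentzian signature, where it had been settled for
real analytic metrics. As an application, we show that a non-linearizable zero
lies in the closure of a conformally flat open set, unless it belongs to one
family of saddle-nodes. Then we realize every member of this family on a smooth
metric which is conformally flat on no open set.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a Lorentzian manifold of class $C^\infty$ and of dimension
$n\geq 3$. Let $X$ be a conformal vector field which vanishes at a point $o$.
The basic examples live on Minkowski space $(\RR^n,\ip{\cdot}{\cdot})$.

\begin{de}
A \emph{M\"obius field} is a vector field
\begin{equation*}
Z(x)=\lambda x+Bx+Q_b(x),\qquad Q_b(x)=2\ip{b}{x}x-\ip{x}{x}b,
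\end{equation*}
where $\lambda\in\RR$, $B\in\mathfrak{so}(1,n-1)$ and $b\in\RR^n$.
\end{de}

By Liouville's theorem these are all the conformal fields of Minkowski space
vanishing at the origin. On a curved manifold, the $2$-jet of $X$ at $o$ still
determines a M\"obius field, called the \emph{holonomy field} of $X$. Frances and
Melnick \cite{FM} asked, in any signature, whether $X$ is always conjugate near
$o$ to its holonomy field. For a Killing field or a homothety the exponential map
gives such a conjugacy. In general it does not, because $X$ need not preserve any
affine connection.

Let us review what is known. In Riemannian signature, $X$ is linearizable or a
neighborhood of $o$ is conformally flat (see \cite{F2}). Frances and Melnick
proved the same alternative for \emph{real analytic} Lorentzian metrics
\cite{FM}. In both settings the normal form follows, since a flat conformal chart
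turns $X$ into a M\"obius field. For smooth indefinite metrics, under additional
hypotheses such as boundedness of the differential of the flow at $o$, a
non-linearizable zero is known to lie in the closure of a conformally flat open
set (\cite{FM}; see also \cite{F1}, \cite{CM}). This does not describe $X$ on a
whole neighborhood of $o$. The zero set of $X$ was determined by Derdzinski
\cite{De}. More recent rigidity results assume analyticity and compactness
\cite{DFMPZ}, or local homogeneity \cite{LMZ}.

The purpose of this paper is to treat smooth Lorentzian metrics with no further
hypothesis.

Our first result (Theorem A) says that $X$ is always $C^\infty$ conjugate to its
holonomy field near $o$. Since no flat chart around $o$ is available, we proceed
in two steps. We first show that the conformal curvature vanishes to infinite
order along the orbits which stay near $o$ for all time, positive and negative.
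Here we use the method of \cite{F1}, \cite{FM}, which compares the flow with its
model along developed curves. We then remove the remaining error by a change of
coordinates which is in general not conformal. This step adapts the techniques of
Sternberg \cite{St}, Nelson \cite{Ne} and Takens \cite{Ta} to zeros which are not
hyperbolic, may be non-isolated, and may carry open sets of homoclinic orbits.
From the proof we deduce that a non-linearizable zero lies in the closure of a
conformally flat open set, with one exception (Corollary B).

The last section is devoted to the exception. In null coordinates it is the
saddle-node
\begin{equation*}
u\pa_u-v\pa_v+Q_b,\qquad b \text{ orthogonal to } \pa_u,\pa_v,
\end{equation*}
possibly with a commuting rotation added. We write down a smooth metric on $\RR^n$
for which this field is conformal and whose conformal curvature is non-zero on a
dense set (Theorem C). Thus the normal form theorem of \cite{FM} survives in the
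smooth category, while the alternative from which it was derived fails even in its
weakest form.

\section{Conformal vector fields near a zero}

We use coordinates $x=(u,y,v)$ on $\RR^n$, with $y=(y_1,\dots,y_{n-2})$, and put
\begin{equation*}
q=\ip{x}{x}=2uv+|y|^2,\qquad |x|^2=u^2+|y|^2+v^2,\qquad \ell=\pa_v .
\end{equation*}
Distances, lengths and the closed balls $B_\e$ about $0$ refer to the Euclidean
norm $|x|$. A smooth object is \emph{flat along} a set if all its derivatives,
including that of order zero, vanish on the set. The geometric property will
always be called \emph{conformal} flatness.

Let $G={\rm O}(2,n)/\{\pm1\}$, let $P$ be the stabilizer of a null line, and let
$\Ein=G/P$. We write $\mathfrak g=\RR^n\oplus\mathfrak p$, with $\RR^n$ abelian,
and regard $\RR^n$ as an open subset of the compact manifold $\Ein$ through
$x\mapsto e^xP$. The M\"obius fields are the fields induced by $\mathfrak p$.

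We need the following standard facts (see \cite[\S 1.6]{CS}). The conformal class
of $g$ determines a principal $P$-bundle $\pi:\hat M\to M$ with a normal Cartan
connection $\omega$, whose curvature $\kappa=d\omega+\frac12[\omega,\omega]$ is
horizontal and $\mathfrak p$-valued. Let $T$ be the Weyl tensor, of type $(1,3)$,
if $n\geq4$, and the Cotton tensor, of type $(0,3)$, if $n=3$. It is conformally
invariant, and it vanishes on an open set exactly when this set is conformally
flat. If $T$ is flat at a point, then $\kappa$ is flat along the fiber over it.
The field $X$ lifts to a $P$-invariant field $\hat X$ with
$\Ll_{\hat X}\omega=0$. Both local flows are denoted by $\f_t$.

\begin{de}
Fix $\hat o\in\pi^{-1}(o)$ and put $h=\omega(\hat X_{\hat o})\in\mathfrak p$. The
\emph{holonomy field} $Z$ of $X$ is the field on $\Ein$ with flow
$\psi_t=e^{th}$.
\end{de}

Changing $\hat o$ conjugates $h$ by an arbitrary element of $P$.

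Let $c:[0,1]\to\RR^n$ be a Lipschitz path with $c(0)=0$. Its \emph{development}
is the path $\hat c$ in $\hat M$ with $\hat c(0)=\hat o$ and
$\omega(\hat c')=c'$. We put $\dev(c)=\hat c(1)$. Paths of length less than a
suitable constant have developments which stay in a fixed compact set; we call
such paths \emph{short}. We write $\exp(\hat x,\xi)$ for the time-one flow of
$\omega^{-1}(\xi)$ starting at $\hat x$. A point $\hat x$ gives a linear frame at
$\pi(\hat x)$, and $T(\hat x)$ denotes $T$ read in this frame.

The first lemma is a version of the comparison principle used in \cite{F1},
\cite{FM}. Put $p_t(x)=e^{-\psi_tx}e^{th}e^{x}\in P$.

\begin{lm}\label{equiv}
Let $x=c(1)$ and suppose that $\psi_s\circ c$ is a short path for every $s$
between $0$ and $t$. Then
\begin{gather}
\f_t(\dev c)=\dev(\psi_tc)\cdot p_t(x),\label{flow}\\
T(\dev c)=D\psi_t(x)^*\,T(\dev(\psi_tc)).\label{pull}
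\end{gather}
\end{lm}
\begin{proof}
As $\f_t\hat o=\hat o\,e^{th}$, the path $\f_t(\hat c)\cdot p_t(c)^{-1}$ starts
at $\hat o$. Since $\f_t$ preserves $\omega$, the value of $\omega$ on its
velocity is computed from $c'$ and $p_t(c)$ by the same formula as in the group
$G$. There the path is $e^{\psi_tc}$, so the value is $(\psi_tc)'$. This proves
\eqref{flow} as long as the flow is defined along $\hat c$, and the formula
prevents the flow from leaving compact sets before time $t$. Finally, $p_t(x)$
acts on $\mathfrak g/\mathfrak p$ as $D\psi_t(x)$, which gives \eqref{pull}.
\end{proof}

Our charts come from families of paths. Let $c_x$ be a path from $0$ to $x$, made
of at most two smooth arcs which depend smoothly on $x$, with $c_0$ constant. Put
\begin{equation*}
\sigma(x)=\dev(c_x),\qquad \Phi=\pi\circ\sigma .
\end{equation*}
For the rays $c_x(s)=sx$ we write $\sigma_0$ and $\Phi_0$.

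\begin{lm}\label{chart}
The map $\Phi$ is a diffeomorphism near $0$. If $\kappa$ is flat along the
development of $c_{x_0}$, then $\sigma^*\omega-dx$ and $\Phi^*X-Z$ are flat at
$x_0$. Moreover, one always has $\Phi_0^*X=Z+O(|x|^3)$.
\end{lm}
\begin{proof}
Write $c=c_x(s)$ and $\hat c=\hat c_x(s)$, and put
\begin{equation*}
\alpha_i=\omega(\pa_{x_i}\hat c)-\pa_{x_i}c,\qquad
a=\omega(\hat X_{\hat c})-\Ad(e^{-c})h .
\end{equation*}
Both vanish at $s=0$. The structure equation and $\Ll_{\hat X}\omega=0$ give
\begin{equation*}
\pa_s\alpha_i+[\pa_sc,\alpha_i]=\kappa(\pa_s\hat c,\pa_{x_i}\hat c),\qquad
\pa_sa+[\pa_sc,a]=\kappa(\pa_s\hat c,\hat X).
\end{equation*}
At $x=0$ the right hand sides vanish, so $D\Phi(0)$ is invertible. If they are
flat at $x_0$ for every $s$, so are the solutions of these linear equations. Now
$\Phi^*X$ is determined by
$\sigma^*\omega(\Phi^*X)\equiv\omega(\hat X)\circ\sigma$ modulo $\mathfrak p$,
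while $Z(x)\equiv\Ad(e^{-x})h$. This proves the second assertion.

For the rays, the right hand sides are $\mathfrak p$-valued, of orders $|x|$ and
$|x|^2$ respectively, and $\pa_sc=x$. Hence the $\RR^n$-components of $\alpha_i$
and $a$ are $O(|x|^2)$ and $O(|x|^3)$.
\end{proof}

Next we list the possible holonomy fields. Let
$N=u\pa_{y_1}-y_1\pa_v$ be the standard null rotation, which annihilates $\ell$.

\begin{pr}\label{list}
After changing $\hat o$ and multiplying $X$ by a non-zero constant, either $Z$ is
linear, or $Z=H+R+Z_0$, where the three terms commute, $R$ is a linear field
which is skew for both $\ip{\cdot}{\cdot}$ and the Euclidean product, and
$(H,Z_0)$ is one of the following:
\begin{center}
\begin{tabular}{lll}
{\bf (a)} & $H=0$, & $Z_0=Q_b$, \ $b=(\pa_u-\pa_v)/\sqrt2$;\\
{\bf (b)} & $H=0$, & $Z_0=Q_b$, \ $b=\pa_{y_1}$;\\
{\bf (c)} & $H=0$, & $Z_0=Q_b$, \ $b=\ell$;\\
{\bf (d)} & $H=0$, & $Z_0=N+Q_b$, \ $b=\pa_{y_2}$;\\
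{\bf (e)} & $H=0$, & $Z_0=N+Q_b$, \ $b=\pa_u$;\\
{\bf (f)} & $H=-y\cdot\pa_y-2v\pa_v$, & $Z_0=Q_b$, \ $b=\ell$;\\
{\bf (g)} & $H=u\pa_u-v\pa_v$, & $Z_0=Q_b$, \ $b=\pa_{y_1}$.
\end{tabular}
\end{center}
One has $Rb=0$, and in {\bf (c)}--{\bf (g)} the field $R$ involves only the
variables $y$.
\end{pr}
\begin{proof}
The inversion $w=x/q$ turns $Z$ into the affine field $(B-\lambda)w-b$, and $P$
into the group of similarities in $w$. Take the real Jordan decomposition of $h$
into commuting hyperbolic, elliptic and nilpotent parts $H$, $R$, $Z_0$. A
semisimple affine field has a zero, so we may assume that $H$ and $R$ are linear.
Then $Z_0=N'+Q_b$ with $N'$ nilpotent, and $b$ is annihilated by the semisimple
part of $B-\lambda$. A translation of $w$ by a vector $a$ in the kernel of this
semisimple part changes $b$ by $N'a$. If $b$ can be made zero, $Z$ is linear.
Suppose that it cannot.

If $H\neq0$, the hyperbolic part of $B$ is a non-zero boost which has $b$ as an
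eigenvector with eigenvalue $\lambda$. The centralizer of a boost contains no
non-zero nilpotent element, so $N'=0$. We get {\bf (f)} if $\lambda\neq0$ and
{\bf (g)} if $\lambda=0$. Here and below, $b$ is normalized by a map
$x\mapsto cx$ with $c\neq0$.

If $H=0$ and $N'=0$, then $b$ lies in $\ker R$, which contains a timelike vector.
We get {\bf (a)}, {\bf (b)} or {\bf (c)} according to the type of $b$.

If $N'\neq0$, the group $e^{tR}$ fixes a timelike vector and a null vector
spanning the image of $N'^2$. So we can choose the coordinates with $N'=N$ and
$R\pa_u=R\pa_{y_1}=R\ell=0$. We may alter $b$ by multiples of $\pa_{y_1}$ and
$\ell$. If $\ip{b}{\ell}=0$ this gives {\bf (d)}. Otherwise we may take
$b=\pa_u+z$, where $z\in\ker R$ is a combination of the $\pa_{y_i}$, $i\geq2$. A
null rotation about $\ell$ in the direction of $z$ commutes with $N$ and $R$ and
removes $z$. This gives {\bf (e)}.
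\end{proof}

Let $\nu_t$ be the flow of $Z_0=N'+Q_b$. Solving the affine equation in $w$, we
find
\begin{equation}\label{nu}
\begin{gathered}
\nu_t(x)=\frac{e^{tN'}x-q\,\beta(t)}{\Delta(t)},\qquad
\beta(t)=\int_0^te^{sN'}b\,ds,\\
\Delta(t)=1-2\ip{e^{tN'}x}{\beta(t)}+q\ip{\beta(t)}{\beta(t)}.
\end{gathered}
\end{equation}
The point $\nu_t(x)\in\Ein$ lies in $\RR^n$ exactly when $\Delta(t)\neq0$.

We can now state the main result.

\begin{ta}
Let $X$ be a conformal vector field on a smooth Lorentzian manifold of dimension
$n\geq3$, and let $o$ be a zero of $X$, with holonomy field $Z$. Then there is a
$C^\infty$ diffeomorphism from a neighborhood of $o$ onto a neighborhood of $0$ in
$\RR^n$ which sends $o$ to $0$ and $X$ to $Z$.
\end{ta}

\subsection*{Proof of Theorem A}\hfill

If $Z$ is linear, $\psi_t$ maps rays to rays, and $\Phi_0^*X=Z$ by \eqref{flow}.
From now on $Z$ is one of the fields {\bf (a)}--{\bf (g)}.

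\medskip
\noindent{\bf I. Flat perturbations.}
This step does not involve the metric. Let $\varpi(t)$ be one of the functions
$1+t$ and $e^t$, and suppose that for every $k$ the $C^k$ norms of $\psi_{\pm t}$
on $\Ein$ are bounded by a constant times a power of $\varpi(t)$, $t\geq0$. This
always holds for $e^t$, and it holds for $1+t$ if $H=0$.

We say that a pair of closed sets $K^+,K^-\subset B_\e$ containing $0$, with
intersection $K$, is \emph{admissible} if for some constants $C,c>0$:
\begin{enumerate}
\item an orbit segment of $Z$ which lies in $B_\e$ and meets $K^\pm$ is contained
in $K^\pm$;
\item if $\psi_sx\in B_\e$ for $0\leq s\leq t$, then
$d(x,K^+)+d(\psi_tx,K^-)\leq C\varpi(t)^{-c}$;
\item $d(x,K)\leq C\big(d(x,K^+)+d(x,K^-)\big)^{c}$ for $x\in B_\e$.
\end{enumerate}

\begin{lm}\label{trap}
If $H=0$, the sets
\begin{equation*}
K^\pm=\{x\ ;\ \psi_{\pm t}x\in B_\e\ \text{for all}\ t\geq0\}
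\end{equation*}
form an admissible pair for $\varpi(t)=1+t$.
\end{lm}
\begin{proof}
Condition (1) is clear. Since $e^{tR}$ preserves $B_\e$, $K^\pm$ and distances, we
may replace $\psi_t$ by $\nu_t$, which is rational in $(t,x)$. So $K^\pm$ are
compact and semialgebraic, and (3) is the {\L}ojasiewicz inequality. For fixed
$t$, the maximum of the left hand side of (2) is a semialgebraic function of $t$.
It tends to $0$ as $t\to\infty$, by compactness. Such a function is $O(t^{-c})$
for some $c>0$. (For both facts see \cite[\S 2.6]{BCR}.)
\end{proof}

\begin{lm}\label{split}
Let $(K^+,K^-)$ be admissible. A smooth vector-valued function $Y$, supported in
the interior of $B_\e$ and flat along $K$, is a sum $Y_++Y_-$ of smooth functions
with no larger support, such that $Y_\pm$ is flat along $K^\pm$. Moreover $Y_+$
vanishes where $d(\cdot,K^+)<c'\,d(\cdot,K^-)$, for some $c'>0$.
\end{lm}
\begin{proof}
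Let $d^\pm$ be regularized distances to $K^\pm$: they are comparable to
$d(\cdot,K^\pm)$, smooth outside $K^\pm$, and their derivatives of order $k$ are
$O((d^\pm)^{1-k})$ \cite[Ch.~VI, \S 2]{Ste}. Outside $K$, let $\vartheta$ be a
smooth function of $d^+/d^-$, equal to $1$ where $d^+\leq d^-$ and to $0$ where
$d^+\geq2d^-$. By (3), its derivatives are bounded by negative powers of
$d(\cdot,K)$. Take $Y_-=\vartheta Y$ and $Y_+=(1-\vartheta)Y$.
\end{proof}

\begin{pr}\label{conj}
Let $(K^+,K^-)$ be admissible, and let $Y$ be a vector field near $0$ which is
flat along $K$. Then $Z+Y$ is smoothly conjugate to $Z$ near $0$, by a
diffeomorphism fixing $0$.
\end{pr}
\begin{proof}
We may assume that $Y$ is supported in the interior of $B_{\e/2}$. Suppose first
that $Y$ is flat along $K^-$. We use a wave operator, as in \cite{Ne}. Orbits
which leave $B_\e$ may come back, so we add a variable which records their exit.

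Choose a smooth function $V\geq0$ on $\Ein$, zero on $B_{\e/2}$, whose integral
along every orbit segment joining $B_{\e/2}$ to $\pa B_\e$ exceeds $2$. Choose
$\chi\in C_c^\infty(-1,1)$ equal to $1$ near $0$. On $\Ein\times\RR$, with
coordinate $r$ on the second factor, put
\begin{equation*}
\bar Z=Z+V\pa_r,\qquad \bar Y=\chi(r)Y .
\end{equation*}
Let $\bar\psi_t$ and $\bar\f_t$ be the flows of $\bar Z$ and $\bar Z+\bar Y$. The
derivatives of $\bar\psi_{\pm t}$ are still bounded by powers of $\varpi(t)$. The
maps $F_t=\bar\psi_{-t}\circ\bar\f_t$ form the flow of the time-dependent field
$Y_t=\bar\psi_t^*\bar Y$.

Let $(x,r)\in U=B_{\e/2}\times(-1,1)$ and $t\geq0$. If $\bar\psi_t(x,r)$ is in the
support of $\bar Y$, the choice of $V$ shows that $\psi_sx\in B_\e$ for
$0\leq s\leq t$. By (2) and the flatness of $Y$ along $K^-$,
\begin{equation}\label{decay}
\|Y_t\|_{C^k(U)}\leq C_{k,m}\,\varpi(t)^{-m}\quad\text{for all } k,m .
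\end{equation}
By (1), $Y_t$ is flat along $U\cap(K^-\times\RR)$, and in particular at $(0,0)$.
Gronwall's inequality now shows that $F_t$ keeps a fixed neighborhood of $(0,0)$
inside $U$, and converges there in $C^\infty$ as $t\to\infty$. For the limit $F$,
the difference $F-\id$ is flat along $K^-\times\RR$. From
$\bar\psi_s\circ F_{t+s}=F_t\circ\bar\f_s$ we get
$\bar\psi_s\circ F=F\circ\bar\f_s$.

Let $f(x)$ be the $\Ein$-component of $F(x,0)$. Near $(0,0)$ we have $V=0$ and
$\chi=1$. So $f$ is a local diffeomorphism with $f_*(Z+Y)=Z$, and $f-\id$ is flat
along $K^-$. Reversing time, we obtain a conjugacy also when $Y$ is flat along
$K^+$.

In general write $Y=Y_++Y_-$ by Lemma \ref{split}, and let $f$ be the map just
constructed for $Y_-$. Then $f_*(Z+Y)=Z+f_*Y_+$, and $f_*Y_+$ is flat along $K$.
If $x\in K^+\setminus K$ is close to $0$, then
$|f^{-1}(x)-x|=O(d(x,K^-)^2)$, so $Y_+$ vanishes near $f^{-1}(x)$. Thus $f_*Y_+$
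is flat along $K^+$ near $0$, and it can be removed in turn.
\end{proof}

\medskip
\noindent{\bf II. Invariant curvature tensors.}
The Lorentzian signature enters through the next lemma, which is a form of the
degeneration argument of \cite{F1}, \cite{FM}. We call a Weyl tensor $W$ on
$\RR^n$ \emph{aligned} if $W(\ell,a,\ell,a')=0$ for all $a,a'\in\ell^\perp$. For
$n=3$, every Cotton tensor is declared to be aligned.

\begin{lm}\label{weyl}
Let $L_j\to L$ be a convergent sequence of linear conformal maps of $\RR^n$, and
let $T_j\to T_\infty$ be algebraic Weyl tensors $($Cotton tensors if $n=3)$. Then
$L_j^*T_j\to0$ in each of the following cases:
\begin{enumerate}
\item $L=0$;
\item the image of $L$ is $\RR\ell$ and $T_\infty$ is aligned.
\end{enumerate}
Moreover, a Weyl tensor annihilated by a non-zero infinitesimal null rotation
about $\ell$ is aligned.
\end{lm}
\begin{proof}
Write $L_j=k_ja_jk_j'$, where $k_j,k_j'$ preserve both quadratic forms, and $a_j$
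multiplies $\ell,\pa_{y_i},\pa_u$ by $\lambda_1\geq\lambda_2\geq\lambda_3>0$, with
$\lambda_1\lambda_3=\lambda_2^2$. In both cases $\lambda_1$ is bounded and
$\lambda_2\to0$. A Cotton tensor is skew in two of its arguments, so $a_j^*$
multiplies its components by at most $\lambda_1^2\lambda_2$. For a Weyl tensor of
type $(1,3)$, the components $W(\ell,\pa_{y_i},\ell,\pa_{y_k})$ are multiplied by
$\lambda_1^2$, and all the others, up to symmetries, by at most
$\lambda_1\lambda_2$. In case (1), $\lambda_1\to0$. In case (2), the line
$k_j\RR\ell$ tends to $\RR\ell$, so the first components of $k_j^*T_j$ tend to
$0$.

A null rotation about $\ell$ is the raising operator of an
$\mathfrak{sl}_2$-triple whose semisimple element is a boost. For
$a,a'\in\ell^\perp$ the tensor $\ell\otimes a\otimes\ell\otimes a'$ is a sum of
vectors of positive weight. Hence it lies in the image of the raising operator,
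and an invariant linear form vanishes on it.
\end{proof}

\begin{lm}\label{formal}
Suppose that $Z_0=Q_b$ and that $T$ is not flat at $o$. Then the homogeneous term
$T_0$ of lowest degree of $\Phi_0^*T$ satisfies $\Ll_{Q_b}T_0=0$.
\end{lm}
\begin{proof}
The jets of given order of diffeomorphisms fixing $0$ form an algebraic group,
which acts algebraically on jets of tensors. Jordan decompositions are preserved
by these actions and by truncation. So the Taylor series of $\Phi_0^*X$ has a
formal nilpotent part, which annihilates the Taylor series of $\Phi_0^*T$. By
Lemma \ref{chart} this nilpotent part is $Q_b+O(|x|^3)$. Take the term of lowest
degree.
\end{proof}

The paths to which we apply Lemma \ref{equiv} consist of at most two rational arcs
of bounded degree. Each coordinate has a bounded number of intervals of
monotonicity on such a path. We can therefore fix $r_0>0$ such that all these
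paths are short as soon as they lie in $B_{r_0}$. We take $r_0$ small enough for
the charts below to be defined, and $0<\e<r_0/2$.

\medskip
\noindent{\bf III. The cases (a)--(e).}
Here $\psi_t=e^{tR}\nu_t$. By \eqref{nu}, as $t\to\infty$ the maps $\nu_t$
converge locally in $C^\infty$ to a map $\Pi$, on an open set $\Omega$ which is
preserved by the flow within $\RR^n$:
\begin{equation*}
\begin{array}{c|l|c|c|l}
 & \Delta(t) & \Omega & \Pi(x) & \delta_s(x)\\ \hline
{\bf (a)} & 1-2t\ip{b}{x}-t^2q & q\neq0 & 0 & sx\\
{\bf (b)} & 1-2ty_1+t^2q & q\neq0 & 0 & sx\\
{\bf (c)} & 1-2tu & u\neq0 & (q/2u)\,\ell & (s^2u,sy,v)\\
{\bf (d)} & 1-2ty_2+t^2q & q\neq0 & -(u/2q)\,\ell & (s^2u,sy,v)\\
{\bf (e)} & 1-2tv+t^2y_1+\frac{t^3}{3}u-\frac{t^4}{12}q & q\neq0 & 0 &
(s^3u,s^2y,sv)
\end{array}
\end{equation*}
For $0\leq s\leq1$ the maps $\delta_s$ in the last column do not increase the norm
and commute with $e^{tR}$. They satisfy
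\begin{equation}\label{dil}
\nu_t\circ\delta_s=\delta_s\circ\nu_{s^mt},
\end{equation}
with $m=2$ in {\bf (c)} and $m=1$ otherwise. In {\bf (c)} and {\bf (d)} the line
$\RR\ell$ consists of zeros of $Z$.

Let $c_x$ be the segment from $0$ to $\delta_0x$, followed by the arc
$s\mapsto\delta_sx$, and let $\Phi$ be the corresponding chart. Put
\begin{equation*}
S=\{x\in\Omega\ ;\ \sup_{t\geq0}|\nu_tx|<r_0\}.
\end{equation*}
This set is open, because the convergence to $\Pi$ is locally uniform. By
\eqref{dil} it is preserved by $\delta_s$ for $0<s\leq1$, and
$\psi_tc_x\subset B_{r_0}$ for $x\in S$ and $t\geq0$.

\begin{lm}\label{open}
The open set $\Phi(S)$ is conformally flat.
\end{lm}
\begin{proof}
Let $x\in S$. We let $t\to\infty$ in \eqref{pull}, passing to subsequences when
necessary. In {\bf (a)}, {\bf (b)} and {\bf (e)} we have $D\psi_t(x)\to0$, and
Lemma \ref{weyl} gives $T(\dev c_x)=0$.

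In {\bf (c)} and {\bf (d)} the limit of $D\psi_t(x)$ has its image in $\RR\ell$.
By \eqref{dil},
\begin{equation*}
d(\psi_t\delta_sx,\RR\ell)\leq s\cdot d(\nu_{s^mt}x,\RR\ell),
\end{equation*}
which tends to $0$ uniformly in $s\in[0,1]$. The paths $\psi_tc_x$ have bounded
length. Parametrized at constant speed, they subconverge uniformly to a path in
$\RR\ell$, and their velocities converge weakly. Since the equation of the
development is linear in the velocity, $\dev(\psi_tc_x)$ converges to a point
$\hat p=\exp(\hat o,v_0\ell)$. It remains to see that $T(\hat p)$ is aligned.

Apply \eqref{flow} to the segment from $0$ to $v_0\ell$. It shows that
$\pi(\hat p)$ is a zero of $X$, whose holonomy field with respect to $\hat p$ is
$x\mapsto Z(x+v_0\ell)$. In {\bf (d)}, the nilpotent part of its linear term is
\begin{equation*}
\xi\longmapsto N\xi+2v_0\big(\ip{b}{\xi}\ell-\ip{\ell}{\xi}b\big).
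\end{equation*}
This is a non-zero null rotation about $\ell$, and it annihilates $T(\hat p)$. In
{\bf (c)}, the field $Q_\ell=2u^2\pa_u+2u\,y\cdot\pa_y-|y|^2\pa_v$ does not depend
on $v$, so the holonomy field at $\hat p$ is again $Z$. If $T(\hat p)\neq0$, Lemma
\ref{formal} shows that it is annihilated by $DQ_\ell(x)$ for every $x$, and
$DQ_\ell(\pa_{y_1})=2N$. In both cases Lemma \ref{weyl} applies.
\end{proof}

\begin{lm}\label{closure}
Let $K$ be the set of points whose whole orbit lies in $B_\e$. For $x\in K$ the
path $c_x$ lies in $\bar S$.
\end{lm}
\begin{proof}
If $x\in\Omega$ and $|\Pi(x)|<r_0$, then $\nu_tx\in S$ for large $t$, so
$\Pi(x)\in\bar S$. Hence $0\in\bar S$, and in {\bf (c)}, {\bf (d)} the set
$\bar S$ contains $\RR\ell\cap B_\e$. As $\bar S$ is preserved by $\delta_s$, it
is enough to prove $K\subset\bar S$. Clearly $K\cap\Omega\subset S$. Let $x\in K$,
so that $\Delta>0$ on $\RR$, and suppose $x\notin\Omega$.

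In {\bf (a)} we have $q=0$, hence $\ip{b}{x}=0$, and so $x=0$.

In {\bf (b)} we have $q=y_1=0$. For $x'=x-\eta b$ with $\eta>0$, formula
\eqref{nu} gives $\Delta=(1+t\eta)^2$ and $|\nu_tx'|\leq|x|+\eta$ for $t\geq0$.
Thus $x'\in S$ for small $\eta$.

In {\bf (c)} we have $u=0$, and $\nu_tx=x-tq\ell$ is bounded. So $q=|y|^2=0$ and
$x\in\RR\ell$.

In {\bf (d)} we have $q=y_2=0$, and $\nu_tx=e^{tN}x$ is bounded. So $u=0$, then
$y=0$, and $x\in\RR\ell$.

In {\bf (e)} we have $q=0$. A polynomial of degree three has a real root, so
$u=0$. Then $y=0$ and $\Delta=1-2tv$, whence $x=0$.
\end{proof}

An initial part of $c_x$ is, up to parametrization, the path of our family
attached to its endpoint. So the development of $c_x$ lies over $\Phi(c_x)$. By
Lemmas \ref{open} and \ref{closure}, $\kappa$ is flat along this development when
$x\in K$. By Lemma \ref{chart}, $\Phi^*X-Z$ is flat along $K$. Lemma \ref{trap}
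and Proposition \ref{conj} now prove the theorem in the cases
{\bf (a)}--{\bf (e)}.

\medskip
\noindent{\bf IV. The cases (f) and (g).}
Write $\RR^n=C\oplus\Nn$, where $C=\ker H$ and $\Nn$ is the sum of the other
eigenspaces of $H$. Thus $C$ is the $u$-axis in {\bf (f)} and the $y$-space in
{\bf (g)}. Its closure in $\Ein$ is an invariant circle or sphere, on which
$\psi_t=e^{tR}\nu_t$. Let $K_\e$ be the set of points of $C$ whose whole orbit
lies in $B_\e$.

In {\bf (f)}, $K_\e=\{0\}$. In {\bf (g)}, the flow $\nu_t$ on $C$ is the
translation $w\mapsto w-tb$ in the coordinate $w=y/|y|^2$. Hence
$K_\e\setminus\{0\}$ is given by $|w^\perp|\geq1/\e$, where $w^\perp$ is the
component orthogonal to $b$. In particular $K_\e$ is star-shaped, and $K_{2\e}$ is
a neighborhood of $K_\e\setminus\{0\}$ in $C$.

\begin{lm}\label{centre}
The curvature $\kappa$ is flat along $\sigma_0(K_{2\e})$. In {\bf (f)}, the point
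$o$ lies in the closure of a conformally flat open set.
\end{lm}
\begin{proof}
In {\bf (f)} the flow is
\begin{equation*}
\psi_t(u,y,v)=\frac{\big(u,\ e^{-t}e^{tR}y,\ e^{-2t}(v-tq)\big)}{1-2tu}.
\end{equation*}
If $x$ is small and $u<0$, the images of the ray to $x$ stay in $B_{r_0}$ for
$t\geq0$, and $D\psi_t(x)\to0$. By \eqref{pull} and Lemma \ref{weyl}, $T$ vanishes
at $\Phi_0(x)$. This proves both assertions.

Consider {\bf (g)}. Suppose that $T$ is not flat at $o$. Lemma \ref{formal} gives
a non-zero polynomial field $T_0$ of algebraic Weyl or Cotton tensors on $\RR^n$,
invariant under $\nu_t$. On the open set $\{q>0,\ y_1<0\}$ the flow $\nu_t$ stays
in $\RR^n$ for $t\geq0$, and tends to $0$ together with its differential. By Lemma
\ref{weyl}, $T_0$ vanishes there, which is absurd. So $\kappa$ is flat at $\hat o$.

Now let $y\in K_{2\e}\setminus\{0\}$ and let $c$ be the ray to $y$. The paths
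$\psi_tc$ lie in $B_{2\e}$. In the coordinate $w$, the path $\nu_tc$ lies on the
line $\RR y-tb$. As $y\notin\RR b$, the length of $\psi_tc$ is $O(1/|t|)$. Regard
$\kappa$ as a function on $\hat M$, and let $J$ be its iterated derivative of some
order along the fields $\omega^{-1}(\xi)$. Then $J$ is a $\f_t$-invariant,
$P$-equivariant function with values in a finite-dimensional representation of
$P$. By \eqref{flow},
\begin{equation*}
J(\sigma_0(y))=p_t(y)^{-1}\cdot J(\dev(\psi_tc)),\qquad t\in\RR .
\end{equation*}
The last factor is $O(|t|^{-m})$ for every $m$, since $\kappa$ is flat at
$\hat o$. Moreover $p_t(y)=e^{tH}p_t'$, where $p_t'$ commutes with $H$, and $p_t'$
and its inverse grow at most polynomially. Project the equality onto an eigenspace
of $H$, and let $t$ tend to $+\infty$ or to $-\infty$ so that $e^{-tH}$ stays
bounded on it. We obtain $J(\sigma_0(y))=0$.
\end{proof}

The curvature need not vanish on the rest of $\Phi_0(C)$. We compensate for this
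by a better choice of frames over $C$.

\begin{lm}\label{first}
For small $\e$ there is a chart $\Phi$, defined near $C\cap B_\e$, such that
$\Phi(0)=o$ and $\Phi^*X-Z$ is flat along $K_\e$ and is $O(d(\cdot,C)^2)$.
\end{lm}
\begin{proof}
We first construct a smooth map $\Psi$ from $C\cap B_\e$ to $\hat M$, equal to
$\sigma_0$ on $K_{2\e}\cap B_\e$, with the same Taylor series as $\sigma_0$ at
$0$, and such that for small $t$
\begin{equation}\label{Psi}
\f_t\Psi(z)=\Psi(\psi_tz)\cdot p_t(z).
\end{equation}
In {\bf (f)} the flow maps segments of $C$ starting at $0$ to such segments, so
$\Psi=\sigma_0$ will do.

In {\bf (g)}, let $y\in C$ satisfy $y_1<|y|/2$. Then $\Delta\geq3/4$ for $t\geq0$,
and the forward $\nu_t$-orbit of $y$ is an arc of a circle or line which ends at
$0$ and lies in $B_{2|y|}$. Let $c_y^+$ be this arc, run from $0$ to $y$, and put
$\Psi^+(y)=\dev(c_y^+)$. Define $\Psi^-$ on $\{y_1>-|y|/2\}$ in the same way from
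backward orbits. Since $\psi_t$ commutes with $\nu_s$, both maps satisfy
\eqref{Psi}, by \eqref{flow}.

By Lemmas \ref{centre} and \ref{chart}, $\sigma_0^*\omega=dx$ at the points of
$K_{2\e}$. So the development of any path $c$ in $K_{2\e}$ is $\sigma_0\circ c$,
and $\Psi^\pm=\sigma_0$ on $K_{2\e}$. The overlap of the two domains in $B_\e$
lies in $K_{2\e}$. Therefore $\Psi^+$ and $\Psi^-$ fit together to a smooth map
$\Psi$ outside $0$.

To see what happens at $0$, write $y=s\theta$ with $|\theta|=1$ and, say,
$\theta_1\leq0$. Then $c^+_y=s\,c^+_\theta$ up to parametrization. The arc
$c_\theta^+$ depends smoothly on $\theta$ up to its endpoints, in the parameter
$1/(1+t)$. Hence $\Psi(s\theta)$ is smooth in $(s,\theta)$ up to $s=0$. Since
$\sigma_0^*\omega-dx$ is flat at $0$, the path $\sigma_0\circ c_y^+$ solves the
equation of the development with an error $O(s^m)$, for every $m$. By Gronwall's
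inequality $\Psi(s\theta)-\sigma_0(s\theta)=O(s^m)$ in local coordinates. This
difference is thus flat along $s=0$, so it is a smooth function of $y$, flat at
$0$.

In both cases put
\begin{equation*}
\Phi(z+\xi)=\pi\exp(\Psi(z),\xi),\qquad z\in C,\ \xi\in\Nn .
\end{equation*}
At the points of $K_\e$, this map has the same Taylor series as the chart defined
by the broken lines $0\to z\to z+\xi$. So it is a diffeomorphism near $0$, and
$\Phi^*X-Z$ is flat along $K_\e$ by Lemmas \ref{centre} and \ref{chart}. The germ
of $\Psi$ does not depend on $\e$, which we may therefore decrease. Finally,
$D\psi_t(z)$ commutes with $H$ for $z\in C$, so it preserves $\Nn$. Then
\eqref{Psi} says that $\f_t\circ\Phi$ and $\Phi\circ\psi_t$ have the same $1$-jet
along $C$.
\end{proof}

\begin{lm}\label{all}
After a further change of coordinates fixing $0$, the field $Y=\Phi^*X-Z$ is flat
along $C$ near $0$.
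\end{lm}
\begin{proof}
Let $E_k$ be the bundle over $C$ of $\RR^n$-valued homogeneous polynomials of
degree $k$ on $\Nn$. Its sections are the vector fields vanishing to order $k$
along $C$, modulo those vanishing to order $k+1$. So $\psi_t^*$ and $\Ll_Z$ act on
them. Let $\zeta$ be a section supported in the interior of $B_{\e/2}$ and flat
along $K_\e$. We claim that $\Ll_Za=\zeta$ has a smooth solution on the interior
of $C\cap B_{\e/2}$ which is flat along $K_\e$.

We may assume that $\zeta$ takes values in an eigenbundle of $H$. On it,
$\psi_t^*=e^{\mu t}(e^{tR}\nu_t)^*$ for a real $\mu$, and the second factor grows
at most polynomially in every $C^j$ norm. With $V$ and $\chi$ as in Proposition
\ref{conj}, put
\begin{equation*}
a(z)=-\int_0^\infty\chi\Big(\int_0^tV(\psi_sz)\,ds\Big)\,(\psi_t^*\zeta)(z)\,dt .
\end{equation*}
If this converges with all derivatives, it is flat along $K_\e$ and solves the
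equation, because $V=0$ on $B_{\e/2}$. It does converge if $\mu<0$. If $\mu>0$ we
integrate in negative time instead. Suppose $\mu=0$. Lemmas \ref{trap} and
\ref{split} hold, with the same proofs, for the flow on $C$ and its trapped sets
$K^\pm$, whose intersection is $K_\e$. Write $\zeta=\zeta_++\zeta_-$ accordingly.
The integral converges for $\zeta_-$ by the argument which gave \eqref{decay}, and
the integral in negative time converges for $\zeta_+$. The claim follows.

Now suppose that $Y$ is defined near the interior of $C\cap B_{\e/2}$, is flat
along $K_\e$ there, and vanishes to order $k\geq2$ along $C\cap B_{\e/4}$. Let
$\zeta$ be its Taylor term of degree $k$ in $\xi\in\Nn$, multiplied by a fixed
cut-off function on $C$ which equals $1$ on $B_{\e/4}$ and is supported in the
interior of $B_{\e/2}$. Solve $\Ll_Za=-\zeta$. Along $C\cap B_{\e/4}$,
\begin{equation*}
(\id+a)_*(Z+Y)=Z+Y+[Z,a]+O(|\xi|^{2k-1})=Z+O(|\xi|^{k+1}).
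\end{equation*}
The map $\id+a$ fixes $C$ pointwise, and the new error is again flat along $K_\e$.
So, starting from Lemma \ref{first}, we can iterate over the same part of $C$. The
composites converge as formal series in $\xi$ with smooth coefficients on $C$. By
Borel's lemma, the limit is the Taylor series along $C$ of a smooth local
diffeomorphism.
\end{proof}

To conclude, we apply Proposition \ref{conj} with $\varpi(t)=e^t$ and a small
ball $B_\e$. In {\bf (f)} take $K^+=B_\e$ and $K^-=C\cap B_\e$. The equations
\begin{equation*}
\dot y=(2u-1)y+Ry,\qquad \dot v=-2v-|y|^2
\end{equation*}
show that $|y|^2+v^2$ decays exponentially while the orbit stays in $B_\e$. In
{\bf (g)} take $K^+=B_\e\cap\{u=0\}$ and $K^-=B_\e\cap\{v=0\}$, and use
\begin{equation*}
\dot u=(2y_1+1)u,\qquad \dot v=(2y_1-1)v .
\end{equation*}
Both pairs are admissible, with $K=C\cap B_\e$. By Lemma \ref{all}, Theorem A is
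proved. \qed

\medskip
The proof has also located the conformally flat regions.

\begin{cb}
Let $X$ be a conformal vector field on a smooth Lorentzian manifold of dimension
$n\geq3$, vanishing at $o$. Then at least one of the following holds:
\begin{enumerate}
\item $X$ is smoothly linearizable near $o$;
\item $o$ lies in the closure of a conformally flat open set;
\item a non-zero constant multiple of $X$ is smoothly conjugate near $o$ to a
field of type {\bf (g)}.
\end{enumerate}
\end{cb}
\begin{proof}
If $Z$ is linear we have (1). In the cases {\bf (a)}--{\bf (e)}, Lemmas \ref{open}
and \ref{closure} give (2), and in {\bf (f)} so does Lemma \ref{centre}. In
{\bf (g)}, Theorem A gives (3).
\end{proof}

\section{Conformal saddle-nodes}

We now turn to the third case of Corollary B. Let
\begin{equation*}
Z=u\pa_u-v\pa_v+R+Q_b,\qquad b=\pa_{y_1},
\end{equation*}
where $R$ is any infinitesimal rotation of $y_2,\dots,y_{n-2}$. Near $0$ the zeros
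of $Z$ lie in $\{u=v=0\}$. There, in the coordinate $w=y/|y|^2$, the field is
$Rw-b$, which never vanishes. So $0$ is an isolated zero of $Z$. The linear part of
$Z$, on the other hand, vanishes on the line $\RR b$. Hence $Z$ is not
linearizable, even topologically.

By Lemma \ref{centre}, the conformal curvature is flat at a zero of this type. For
an analytic metric this forces conformal flatness, in agreement with \cite{FM}.
But no open set of orbits stays near the zero in positive or negative time, and
this leaves room for smooth deformations.

\begin{tc}
For every $n\geq3$ and every field $Z$ of type {\bf (g)}, there is a smooth
Lorentzian metric on $\RR^n$ for which $Z$ is conformal and which is not
conformally flat on any non-empty open set.
\end{tc}

\subsection*{Proof of Theorem C}\hfill

Let $g_0=2\,du\,dv+|dy|^2$. On $\{uv\neq0\}$ define
\begin{gather*}
\tau=\tfrac12\log|v/u|,\qquad A_1=y_1-\tau q,\qquad A_2=1-2\tau y_1+\tau^2q,\\
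\Lambda=q^2+A_1^2+A_2^2,\qquad \rho=uv/\Lambda .
\end{gather*}
The identity $A_2+2\tau A_1+\tau^2q=1$ gives
\begin{equation}\label{lower}
\Lambda\geq(1+4\tau^2+\tau^4)^{-1}.
\end{equation}
Let $k=2$ if $n\geq4$ and $k=3$ if $n=3$. We put
\begin{equation}\label{metric}
g=g_0+2uv\,\big(1-e^{F(\rho)}\big)\,d\tau^2,\qquad
F(\rho)=(25\rho^2-1)^k\,e^{-1/\rho^2}.
\end{equation}

\begin{lm}
The tensor $g$ extends to a smooth Lorentzian metric on $\RR^n$, and
$\Ll_Zg=4y_1\,g$.
\end{lm}
\begin{proof}
With $r=\sqrt{|uv|}$ we have
\begin{equation*}
g=2uv\,\big(dr^2/r^2-e^{F(\rho)}d\tau^2\big)+|dy|^2,
\end{equation*}
so $g$ is Lorentzian where $uv\neq0$. On a bounded set,
$|\tau|\leq C+\big|\log|uv|\big|$. By \eqref{lower} it follows that
$\rho=O(|uv|^{1/2})$, and that all derivatives of $\tau$ and $\rho$ are bounded by
negative powers of $|uv|$. Since $F$ is flat at $0$, the tensor $g-g_0$ extends
smoothly by zero across $\{uv=0\}$.

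Next we compute
\begin{equation*}
Z\tau=-1,\quad Zq=2y_1q,\quad Zy_1=2y_1^2-q,\quad Z(uv)=4y_1uv .
\end{equation*}
These give $ZA_1=2y_1A_1$ and $ZA_2=2y_1A_2$, hence $Z\rho=0$. Also
$\Ll_Zd\tau=0$ and $\Ll_Zg_0=4y_1g_0$. The last assertion follows from
\eqref{metric}.
\end{proof}

The metric $g$ is real analytic on each of the four components of $\{uv\neq0\}$.
It therefore suffices to find one point with $T\neq0$ in each of them. Take a
point $x_0$ with $y=0$, $u=\pm1$, $v=\pm1$. At $x_0$ we have
$\tau=A_1=0$, $A_2=1$ and $dA_2=0$, so
\begin{equation*}
\rho=\pm\tfrac15,\qquad d\rho=-\tfrac{3}{25}\,d(uv).
\end{equation*}
The covectors $d(uv)$ and $d\tau$ at $x_0$ are non-null and orthogonal, and $F$
has zeros of order exactly $k$ at $\pm\frac15$. Hence $g$ has the same $k$-jet at
$x_0$ as
\begin{equation*}
g_1=g_0+c\,s^k\,dt^2,\qquad c\neq0,
\end{equation*}
where $s,t$ are orthonormal affine coordinates on the $(u,v)$-plane, centered at
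$x_0$. The value $T(x_0)$ depends only on this jet.

The metric $g_1$ is the product of a surface with the flat space $\RR^{n-2}$. If
$n\geq4$, the Gauss curvature of the surface is non-zero at $x_0$, so the Weyl
tensor of the product is non-zero there. If $n=3$, the differential of the Gauss
curvature is non-zero at $x_0$, so the Cotton tensor is non-zero there. This
proves Theorem C. \qed

\begin{re}
{\bf (1)}\ The field $Z$ is not Killing, on any neighborhood of $0$, for any
metric conformal to \eqref{metric}, since Killing fields are linearizable. The
same example shows that the conjugacy in Theorem A cannot in general be chosen
conformal on any open set, even for a non-linearizable field.

\smallskip
\noindent{\bf (2)}\ Our results are local. The metric \eqref{metric} lives on a
non-compact manifold, so it does not contradict the Lorentzian Lichnerowicz
conjecture. Nor do we treat the question of \cite{FM} in signature $(p,q)$ with
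$p,q\geq2$, where Lemma \ref{weyl} is no longer valid.
\end{re}

\end{document}
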